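\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\ve{\varepsilon}
\newcommand\ord{\operatorname{ord}}

\begin{document}

\title{On the second main theorem and hyperbolic complements
for almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a second main theorem for pseudoholomorphic curves in closed almost
complex manifolds of any dimension. It holds for entire curves and for closed
curves of any genus, and it allows truncated counting functions. We deduce
that the complement of $2n+1$ ample hypersurfaces in general position in a
closed almost complex $2n$-manifold is complete hyperbolic. This extends to
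all dimensions the almost complex Green theorem, proved by Duval for five
lines in the plane.
\end{abstract}

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

In 1977 Green (\cite{Gre}), completing a line of work that goes back to
Bloch, showed that the complement of $2n+1$ hyperplanes in general position
in $\C P^n$ is complete hyperbolic. In 1991 Eremenko and Sodin (\cite{ES})
found a quantitative counterpart. If an entire curve lies in none of $q$
hypersurfaces in general position, of any degrees, then its defects along
them sum to at most $2n$.

These statements make sense for nonintegrable structures. Answering a
question of Ivashkovich, Duval (\cite{D1}) proved Green's theorem for five
lines in $\C P^2$ with an arbitrary tame almost complex structure. Later
results also concern lines in a plane. They are the Bloch theorem of Saleur
(\cite{Sa}), Duval's second main theorem for elliptic projective planes
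(\cite{D2}), and the second main theorem of Huynh and Chen for Brody curves
(\cite{HC}). All of them use the pencil of lines through a point, which
projects curves quasiconformally in real dimension four. As far as we know,
both Green's theorem and the second main theorem have remained open in higher
dimensions.

Here we prove both. Let $(M^{2n},\omega)$ be a closed symplectic manifold
with any tame structure $J$. Let $D_1,\dots,D_q$ be $J$-complex hypersurfaces
dual to $d_j[\omega]$, and let $\kappa$ be the largest number of them that
meet a set of two points. In general position $\kappa\le2n$. For each
$\ve>0$ there is a number $k$ such that every entire curve of infinite area
satisfies
\[
(q-\kappa-\ve)\,T_\omega(r)\le\sum_{j=1}^q\frac1{d_j}\,N_k(r,D_j)
\tag{$*$}
\]
outside a set of radii of finite logarithmic measure. Here $T_\omega$ is the
characteristic function, and $N_k$ counts only the intersections of
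multiplicity at most $k$. A parallel inequality holds for closed curves
(Theorem~4). If $\kappa<q$, the complement of the hypersurfaces is complete
hyperbolic and hyperbolically embedded (Theorem~5). For hyperplanes in
$\C P^n$ the coefficient $q-\kappa$ is optimal for every $J$ (Proposition~6).
By Donaldson's construction such configurations exist, for suitable $J$, in
every closed integral symplectic manifold (Proposition~7). The method also
gives a defect relation for points, which needs no hypersurfaces and holds
for all tame $J$.

The idea of dividing the potentials by the area and studying their
$\delta$-subharmonic limits is due to Eremenko and Sodin. Proposition~3 is a
variant of their main lemma; compare also \cite{Er}. The Poincar\'e--Lelong
formula with a bounded error form, and its disappearance under such a
normalization, are used for lines in the plane in \cite{D2,HC}. The role of
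lines meeting a divisor in two points was pointed out in the integrable case
by Zaidenberg (see \cite{Za}). In that case truncated inequalities are known
by algebraic methods (see \cite{AP}). We obtain truncation instead from an
inequality that is uniform over all discs and cylinders, summed over the
thick--thin decomposition of the punctured source. The constants come from
compactness arguments and are not effective.

\chapter{Weil functions and their elementary properties}

Throughout, $(M^{2n},J)$ is a closed smooth almost complex manifold with a
$J$-invariant metric. A \emph{curve} is a pseudoholomorphic map
$u:\Sigma\to M$ of a connected Riemann surface, and $a_u$ is its area
measure on $\Sigma$. A \emph{hypersurface} is a closed $J$-invariant
submanifold of real codimension two. We write $\Delta_r=\{|z|<r\}$ and
$\Delta=\Delta_1$. On a Riemann surface we put
$d^cf=-\frac1{2\pi}df\circ i$, so that $dd^c\log|z|=\delta_0$.

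\begin{dfn}
Let $\omega$ be a smooth 2-form on $M$ which is nonnegative on complex lines.
A \emph{Weil function} for $\omega$ is a continuous function
$v:M\to[0,+\infty]$, given together with a bounded Borel 1-form $\beta$, with
the following property. For every curve $u$ not contained in the
\emph{polar set} $Z=\{v=+\infty\}$, the function $v\circ u$ is locally
integrable and the distribution
\[
\nu_u=u^*\omega-dd^c(v\circ u)+d(u^*\beta) \tag{1}
\]
is a positive measure. For curves contained in $Z$ we put $\nu_u=0$.
\end{dfn}

\begin{prop}
{\rm(i)} Let $D$ be a hypersurface. Let $\omega$ be closed and nonnegative on
complex lines, with $[\omega]=c\,PD[D]$, $c>0$. Then $\omega$ has a Weil
function $v=-c\log|s|$, where $s$ is a section of a Hermitian line bundle
vanishing transversally exactly on $D$. A curve not contained in $D$ meets it
in a discrete set, with positive multiplicities, and
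$\nu_u=c\sum_z\ord_z(u,D)\,\delta_z$.

{\rm(ii)} If $\omega$ tames $J$, then for each $x\in M$ it has a Weil
function with polar set $\{x\}$, equal to
$-c_x\log\operatorname{dist}(\cdot,x)+O(1)$ with $c_x>0$.
\end{prop}

\begin{proof}
(i) We may take $c=1$. Pull the normal bundle of $D$ back to a tubular
neighborhood, and extend it trivially by means of its tautological section.
This gives a line bundle $L$ with $c_1(L)=PD[D]$ and a section $s$ whose
derivative along $D$ is complex linear. Choose a metric with $|s|\le1$ and a
unitary connection with Chern form $\omega$. Put $\alpha=\nabla s/s$. The
smooth form $\nabla s+i\nabla s\circ J$ vanishes on $D$, so
\[
\beta=\frac1{2\pi}\operatorname{Im}(\alpha+i\alpha\circ J)
\]
is bounded on $M\setminus D$. We extend it by zero.

In a local unitary frame write $\nabla=d+iA$, so that $\omega=-dA/2\pi$. The
function $f=s\circ u$ satisfies $|\bar\partial f|\le C|f|$ locally. By the
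similarity principle (\cite{MS}), locally $f=e^\varphi f_0$ with
$\varphi\in W^{1,p}$, $p>2$, and $f_0$ holomorphic. So either $u$ lies in
$D$, or the zeros are isolated and of positive order, and
$v\circ u\in W^{1,1}_{\rm loc}$. Since $dv=-\operatorname{Re}\alpha$, in the
second case we have
\[
d^c(v\circ u)=u^*\beta-\frac1{2\pi}\,u^*A
-\frac1{2\pi}\,(d\operatorname{Im}\varphi+d\arg f_0).
\]
Applying $d$ in the sense of distributions gives the formula for $\nu_u$.

(ii) Take coordinates centered at $x$ in which $J(0)$ is standard. By
Chirka's lemma (\cite{IR}) there is $A>0$ such that, near $0$, the function
$\phi=\log|z|+A|z|$ is subharmonic or identically $-\infty$ on every curve.
Let $\chi\ge0$ be a cutoff function equal to 1 near $x$ and supported where
this holds and $\phi<0$. Then $v=-c_x\chi\phi$ and $\beta=0$ have the
required property for small $c_x$.
\end{proof}

The next two statements belong to potential theory in the plane.

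\begin{prop}
Let $\Omega\subset\C$ be a bounded domain. Let $w_m\ge0$ be locally
integrable functions on $\Omega$ with $dd^cw_m=\lambda_m-\nu_m+d\gamma_m$.
Assume that the signed measures $\lambda_m$ have bounded total variation,
that $\nu_m\ge0$, and that the 1-forms $\gamma_m$ are bounded in
$L^2(\Omega)$. Then a subsequence of $w_m$ either tends to $+\infty$ almost
everywhere, or converges in $L^1_{\rm loc}(\Omega)$ and almost everywhere.
\end{prop}

\begin{proof}
Extend $\lambda_m$ and $\gamma_m$ by zero and put
$p_m=\log|\cdot|*(\lambda_m+d\gamma_m)$. The kernel and its gradient are
locally integrable, so $p_m$ is precompact in $L^1(\Omega)$. We may assume
that it converges in $L^1(\Omega)$ and almost everywhere. The function
$w_m-p_m$ agrees almost everywhere with a superharmonic function, and it is
at least $-p_m$. By the mean value inequality these superharmonic functions
are locally uniformly bounded below. Hence a subsequence of them tends to
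$+\infty$ locally uniformly or converges in $L^1_{\rm loc}$
(\cite{Ho}, Theorem~4.1.9).
\end{proof}

\begin{prop}
Let $w_j\ge0$, $j\in Q$, be finitely many locally integrable functions on a
plane domain. Suppose that $dd^cw_j=f_j\lambda$, where $\lambda$ is a
positive Radon measure and $f_j\in L^1_{\rm loc}(\lambda)$. Let $\mathcal F$
be a family of subsets of $Q$, closed under taking subsets, which contains
$\{j:w_j(z)>0\}$ for Lebesgue almost every $z$. Then for $\lambda$-almost
every $z$ the set $\{j:f_j(z)>0\}$ is a union of two members of $\mathcal F$.
\end{prop}

\begin{proof}
By the Besicovitch differentiation theorem, $\lambda$-almost every $z$ is a
Lebesgue point of all $f_j$ with respect to $\lambda$ and satisfies
$\liminf_{r\to0}r^{-2}\lambda(B(z,r))>0$. Fix such a point and put
$P=\{j:f_j(z)>0\}$. There are radii $r_m\to0$ with
$\lambda(B(z,2r_m))\le8\lambda(B(z,r_m))$, for otherwise
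$\lambda(B(z,r))=O(r^3)$.

Let $\sigma_m$ be the probability measure on $\Delta_2$ obtained by rescaling
$\lambda|_{B(z,2r_m)}$. We may assume that $\sigma_m\to\sigma$ vaguely. Then
$\sigma(\bar\Delta)\ge1/8$. For $j\in P$ put
\[
g_{jm}(\zeta)=\frac{w_j(z+r_m\zeta)}{f_j(z)\,\lambda(B(z,2r_m))},
\qquad\zeta\in\Delta_2 .
\]
The total variation of $dd^cg_{jm}-\sigma_m$ tends to zero. By Proposition~2
we may assume that $g_{jm}\to g_j$ almost everywhere, where either
$g_j\equiv+\infty$, or $g_j\ge0$ is locally integrable and $dd^cg_j=\sigma$.
For almost every $\zeta$ the set $\{j\in P:g_j(\zeta)>0\}$ lies in
$\mathcal F$. Indeed, for large $m$ it is contained in
$\{j:w_j(z+r_m\zeta)>0\}$.

If all $g_j$ are positive almost everywhere, then $P\in\mathcal F$.
Otherwise some $g_i$ vanishes on a set $E$ of positive area. Let $G$ be the
set of $j\in P$ with $g_j=g_i$ almost everywhere. Since $\sigma\ne0$, the
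function $g_i$ is positive on a set of positive area, and so
$G\in\mathcal F$. For $j\in P\setminus G$ the difference $g_j-g_i$ is either
$+\infty$ or a harmonic function which is not identically zero. It is
therefore nonzero almost everywhere, and so $g_j>0$ almost everywhere on $E$.
Hence $P\setminus G\in\mathcal F$.
\end{proof}

\chapter{Inequalities on discs and cylinders}

Fix Weil functions $(v_j,\beta_j)$ for forms $\omega_j$, $j=1,\dots,q$, with
polar sets $Z_j$. Denote the measures (1) by $\nu_{j,u}$ and put
$\nu_u=\sum_j\nu_{j,u}$. Constants may depend on these data, but never on the
curve.

\begin{dfn}
A set $F\subset\{1,\dots,q\}$ is a \emph{face} if the sets $Z_j$, $j\in F$,
have a common point; the empty set is a face. A set $I$ is
\emph{admissible} if its complement is a union of two faces. For a curve $u$
we put
\[
\theta_u=\min_{I\ \rm admissible}\ \sum_{j\in I}u^*\omega_j ,
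\]
the minimum of the densities being taken pointwise.
\end{dfn}

Clearly $0\le\theta_u\le Ca_u$. Since $M$ is compact and the $v_j$ are
continuous, we also have the following fact:
\[
\text{if $x_m\in M$ and $v_j(x_m)\to+\infty$ for all $j\in F$, then $F$ is a
face.}\tag{2}
\]

\begin{theorem}
For each $\ve>0$ there is a constant $C$ such that
\[
\int\psi\,d\theta_u\le\int\psi\,d\nu_u+\ve\,a_u(\Delta_2)+C
\]
for every curve $u:\Delta_2\to M$ and every 1-Lipschitz function $\psi\ge0$
supported in $\bar\Delta$.
\end{theorem}

\begin{proof}
Suppose that $u_m,\psi_m$ violate the inequality with $C=m$. Then the areas
$A_m=a_{u_m}(\Delta_2)$ are finite and tend to infinity. Pass to a
subsequence along which $\psi_m\to\psi$ uniformly, and
$u_m^*\omega_j/A_m\to\mu_j$ and $\theta_{u_m}/A_m\to\theta$ vaguely. Then
\[
\theta\le\sum_{j\in I}\mu_j\quad\text{for every admissible }I.\tag{3}
\]
Put $w_{jm}=v_j\circ u_m/A_m$. The forms $u_m^*\beta_j/A_m$ have $L^2$ norm
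$O(A_m^{-1/2})$. By (1) and Proposition~2 we may assume that the indices
split into two sets $Q$ and $Q'$ as follows. For $j\in Q$ the functions
$w_{jm}$ converge to some $w_j\ge0$ in $L^1_{\rm loc}$ and almost everywhere.
For $j\in Q'$ they tend to $+\infty$ almost everywhere; this includes the
case where the curves lie in $Z_j$.

For $j\in Q$, formula (1) shows that the positive measures $\nu_{j,u_m}/A_m$
converge as distributions, hence vaguely, to a measure $\nu_j$, and that
\[
dd^cw_j=\mu_j-\nu_j .
\]
Let $\mathcal F$ consist of the sets $F\subset Q$ for which $F\cup Q'$ is a
face. By (2), applied to $x_m=u_m(z)$, it contains $\{j\in Q:w_j(z)>0\}$ for
almost every $z$.

Apply Proposition~3 with $\lambda=\sum_{j=1}^q\mu_j+\sum_{j\in Q}\nu_j$. It
shows that at $\lambda$-almost every point the set
\[
I=\Bigl\{j\in Q:\ \frac{d\mu_j}{d\lambda}\le\frac{d\nu_j}{d\lambda}\Bigr\}
\]
is admissible. Together with (3) this gives $\theta\le\sum_{j\in Q}\nu_j$.
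On the other hand, divide the violated inequality by $A_m$ and drop the
nonnegative terms with $j\in Q'$. In the limit we get
$\int\psi\,d\theta\ge\sum_{j\in Q}\int\psi\,d\nu_j+\ve$, a contradiction.
\end{proof}

For cylinders we need an additive constant that does not depend on the
length. Use the conformal coordinate $t+is$ on $\R\times\R/\Z$. Fix a smooth
nondecreasing function $h(t)$ equal to $0$ for $t\le0$ and to $1$ for
$t\ge1$, and write $h_c(t)=h(t-c)$. For $\ell\in\{1,2,\dots,\infty\}$ put
\[
\tau_\ell=h_0-h_\ell,\qquad U_\ell=(-1,\ell+2)\times\R/\Z,
\]
where $h_\infty=0$.

\begin{prop}
For each $\ve>0$ there is a constant $C$, independent of $\ell$, such that
every curve $u:U_\ell\to M$ satisfies
\[
\int\tau_\ell\,d\theta_u\le\int\tau_\ell\,d\nu_u+\ve\,a_u(U_\ell)+C .
\]
\end{prop}

\begin{proof}
By monotone convergence we may take $\ell$ finite. We have
$\tau_\ell=\sum_{m=1}^\ell e_m$ with $e_m=h_{m-1}-h_m$. Put
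$B_m=(m-2,m+2)\times\R/\Z$. Split $e_m$ into a fixed number of functions
supported in small discs. Theorem~1 then gives a constant $K$ such that
\[
\int e_m\,d\theta_u\le\int e_m\,d\nu_u+\ve\,a_u(B_m)+K .
\]
Call $m$ \emph{light} if $a_u(B_m)\le K/\ve$. For any other $m$ the last two
terms total at most $2\ve\,a_u(B_m)$. Summed over any set of such $m$, they
give at most $8\ve\,a_u(U_\ell)$.

It remains to treat the function
$\tau=\sum_{m=m_0}^{m_1}e_m=h_{m_0-1}-h_{m_1}$, where $m_0$ and $m_1$ are
the first and last light indices, if there are any. Define the fluxes
\[
\Phi_j(c)=\int(v_j\circ u)\,dd^ch_c+\int dh_c\wedge u^*\beta_j ,
\]
with $\Phi_j=\infty$ if $u$ lies in $Z_j$. When the fluxes are finite,
formula (1) gives
\[
\int\tau\,u^*\omega_j-\int\tau\,d\nu_{j,u}=\Phi_j(m_0-1)-\Phi_j(m_1).\tag{4}
\]

\begin{lemma}
There is $K'$ such that for every light $m$ and $c\in\{m-1,m\}$ the set
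$\{j:|\Phi_j(c)|>K'\}$ is a face.
\end{lemma}

Suppose not. After a translation we get a sequence of curves $u_i$ on one
band $B_m$, of area at most $K/\ve$, and a set $F$ which is not a face, such
that $|\Phi_j(c)|\to\infty$ for all $j\in F$. The band is conformally a
bounded plane annulus. So Proposition~2 applies to the functions
$v_j\circ u_i$, unless they are identically $+\infty$. Convergence in
$L^1_{\rm loc}$ would keep $\Phi_j(c)$ bounded. Hence along a subsequence
$v_j\circ u_i\to+\infty$ almost everywhere for all $j\in F$. This contradicts
(2) and proves the lemma.

By the lemma, the set $I$ of those $j$ for which both fluxes in (4) are at
most $K'$ in absolute value is admissible. Therefore
\[
\int\tau\,d\theta_u\le\sum_{j\in I}\int\tau\,u^*\omega_j
\le\int\tau\,d\nu_u+2qK' .
\]
Adding the estimates proves the proposition with $8\ve$ in place of $\ve$.
\end{proof}

\chapter{Second main theorem}

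We first describe a partition of unity. Let $X$ be a complete hyperbolic
surface of finite area $2\pi|\chi|$. In this description all constants are
universal.

By the collar theorem (\cite{Bu}, Chapter~4), $X$ contains $O(|\chi|)$
disjoint annuli, namely the cusps and the collars of short geodesics, outside
which the injectivity radius is bounded below. Each annulus is a cylinder
$(t_-,t_+)\times\R/\Z$, with $t_+=\infty$ for a cusp, and its metric is
$\varrho(t)|dt+i\,ds|$. Both $\varrho$ and $(\log\varrho)'$ are bounded, and
$\varrho$ is bounded below at the finite ends.

In each annulus with $t_+-t_-\ge10$ place a translate of a pair
$(\tau_\ell,U_\ell)$, so that $\tau_\ell=1$ except within $t$-distance 3 of
the finite ends. Let $\varphi$ be 1 minus the sum of these functions. It has
a bounded Lipschitz constant. Its support lies at bounded distance from the
complement of the annuli, so the injectivity radius there is at least some
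constant $\eta\in(0,1)$. Using a maximal $\eta/10$-separated subset of the
support, write $\varphi$ as a sum of $O(|\chi|)$ nonnegative, uniformly
Lipschitz functions supported in balls of radius $\eta/5$. Associate to each
of them the concentric ball of radius $\eta$.

We obtain $O(|\chi|)$ pairs $(\psi_\alpha,V_\alpha)$ with
$\sum\psi_\alpha=1$, and the open sets $V_\alpha$ have bounded overlap. By
Theorem~1 and Proposition~4, for each $\ve>0$ there is $C_\ve$, independent
of $X$, such that every curve $u:X\to M$ satisfies
\[
\int\psi_\alpha\,d\theta_u\le\int\psi_\alpha\,d\nu_u
+\ve\,a_u(V_\alpha)+C_\ve\qquad\text{for all }\alpha.\tag{5}
\]

\begin{theorem}
For each $\ve>0$ there is a constant $C$ with the following property. For
every closed Riemann surface $\Sigma$ of genus $g$, every curve
$u:\Sigma\to M$ and every finite set $S\subset\Sigma$,
\[
\theta_u(\Sigma)\le\nu_u(\Sigma\setminus S)+\ve\,a_u(\Sigma)
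+C\max(0,\,2g-2+\#S).
\]
\end{theorem}

\begin{proof}
If $2g-2+\#S>0$, sum (5) on $X=\Sigma\setminus S$, starting with a smaller
$\ve$. In the remaining cases, adding at most three points to $S$ gives the
inequality with a bounded last term, which we now remove.

For a torus with $S=\emptyset$, apply this weaker inequality to unramified
covers of degree $m$. For a sphere we may assume $S=\{0,\infty\}$, and we
apply it to $u(z^m)$. In both cases the other three terms are multiplied by
$m$. Divide by $m$ and let $m\to\infty$.
\end{proof}

\begin{prop}
For each $\ve>0$ there is a constant $C$ such that for every curve
$u:\C\to M$, every finite set $S\subset\C$, and all $\rho>0$ and
$0<\delta\le1$,
\[
\theta_u(\Delta_{\rho e^{-\delta}})\le\nu_u(\Delta_\rho\setminus S)
+\ve\,a_u(\Delta_\rho)+C(\#S+\delta^{-2}).
\]
\end{prop}

\begin{proof}
Rescale so that $\rho=e^\delta$. Add to $S$ the points of $\Delta_4$ that
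lie on a square lattice of mesh $c\delta$, where $c$ is a small universal
constant. Put $X=\C\setminus S$. Comparing $X$ with the complement of two
adjacent lattice points, we see that its hyperbolic density on $\Delta_3$ is
at least a universal multiple of $1/(c\delta)$. So for small $c$ each of the
balls $V_\alpha$, and each circle $\{t=\rm const\}$ in one of the annuli, has
Euclidean diameter at most $\delta/2$ as soon as it meets $\Delta_2$.

Suppose that such a circle $\gamma$ meets $\Delta$. The circles of its
annulus are nested Jordan curves. Those inside $\gamma$ lie in
$\Delta_{1+\delta/2}$, and so do those that enclose $\gamma$ and meet
$\Delta_2$. By continuity in $t$, the whole annulus lies there. Thus every
$V_\alpha$ that meets $\Delta$ is contained in $\Delta_\rho$. Sum (5) over
these $\alpha$.
\end{proof}

For a measure $\mu$ on $\C$ put
$N(r,\mu)=\int_1^r\mu(\Delta_\rho)\,d\rho/\rho$. We identify a closed
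discrete set with its counting measure. For an entire curve $u$ put
$T(r)=N(r,a_u)$, and let $m_j(r)$ be the mean of $v_j\circ u$ over the circle
$|z|=r$.

\begin{theorem}
For each $\ve>0$ there is a constant $C$ with the following property. Let
$u:\C\to M$ be a curve of infinite area and let $S\subset\C$ be closed and
discrete. Then for $r$ outside a set of finite logarithmic measure
\[
N(r,\theta_u)\le N(r,\nu_u|_{\C\setminus S})+\ve\,T(r)+C\,N(r,S).\tag{6}
\]
Outside the same set, for each $j$ such that $u$ does not lie in $Z_j$,
\[
m_j(r)+N(r,\nu_{j,u})=N(r,u^*\omega_j)+o(T(r)).\tag{7}
\]
\end{theorem}

\begin{proof}
We may take $\ve\le1$. The function $G(r)=T(r)/\log r$ is continuous and
nondecreasing, and it tends to infinity. Put $\delta=G(r)^{-1/3}$. By Borel's
growth lemma, $G(re^\delta)\le(1+\ve)G(r)$ outside a set of finite
logarithmic measure. Indeed, the exceptional set is covered by intervals
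whose logarithmic lengths decrease geometrically. For the remaining large
$r$, the convexity of $T$ in $\log r$ gives
\[
T(r)-T(re^{-\delta})\le\delta\,a_u(\Delta_r)\le T(re^\delta)-T(r)
\le2\ve\,T(r).\tag{8}
\]
Apply Proposition~5 to $S\cap\Delta_\rho$ with this $\delta$, and integrate
against $d\rho/\rho$ over $[1,r]$. By (8) and $\theta_u\le Ca_u$, the left
side is at least $N(r,\theta_u)-O(\ve)T(r)$. Moreover
$\delta^{-2}\log r=T(r)G(r)^{-1/3}=o(T(r))$. This proves (6) after renaming
$\ve$.

Jensen's formula applied to (1) shows that, for almost every $r$, the
remainder in (7) is at most
\[
O(1)+C\int_{1<|z|<r}\frac{|du|}{|z|}\,dx\,dy
\le O(1)+C\sqrt{a_u(\Delta_r)\log r}.
\]
By (8) this is $O(T(r)G(r)^{-1/3})$.
\end{proof}

As a first example, let $\omega$ be any symplectic form taming $J$, and put
$T_\omega(r)=N(r,u^*\omega)$. Take the Weil functions of Proposition~1(ii)
for $q\ge2$ distinct points. Then $\theta_u=(q-2)u^*\omega$. Formulas (6) and
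(7) with $S=\emptyset$ give
\[
\sum_{x\in M}c_x\,\liminf_{r\to\infty}\frac1{2\pi T_\omega(r)}
\int_0^{2\pi}\log^+\frac1{\operatorname{dist}(u(re^{i\vartheta}),x)}
\,d\vartheta\ \le\ 2 .
\]
In particular, an entire curve of infinite area has at most countably many
deficient points.

We now turn to hypersurfaces. Call $D_j$ \emph{ample} if there is a closed
form $\omega_j$ taming $J$ with $PD[D_j]=d_j[\omega_j]$, $d_j>0$. For such
hypersurfaces we use the Weil functions of Proposition~1(i). Consider the
measure $\sum\ord_z(u,D_j)\,\delta_z$, summed only over the points where
$\ord_z(u,D_j)\le k$. We take it to be zero if $u$ lies in $D_j$. Let
$n_k(D_j)$ be its mass for a closed curve, and $N_k(r,D_j)$ its counting
function for an entire curve.

\begin{theorem}
Let $D_1,\dots,D_q$ be ample hypersurfaces. For each $\ve>0$ there are $k$
and $C$ such that the following hold.

{\rm(i)} Every closed curve $u:\Sigma\to M$ of genus $g$ satisfies
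\[
\theta_u(\Sigma)\le\sum_j\frac{n_k(D_j)}{d_j}+\ve\,a_u(\Sigma)
+C\max(0,g-1).
\]

{\rm(ii)} Every entire curve of infinite area satisfies, outside a set of
finite logarithmic measure,
\[
N(r,\theta_u)\le\sum_j\frac{N_k(r,D_j)}{d_j}+\ve\,T(r).
\]
If all $\omega_j$ equal one form $\omega$, then
$\theta_u=(q-\kappa)\,u^*\omega$, where $\kappa$ is the largest number of the
$D_j$ that meet a set of two points. In particular $(*)$ holds.
\end{theorem}

\begin{proof}
Let $S$ be the set of points where $u$ meets, with multiplicity greater than
$k$, some $D_j$ that does not contain it. For a closed curve the
multiplicities along such a $D_j$ sum to $d_j\int u^*\omega_j$. Hence
$\#S\le C_0\,a_u(\Sigma)/k$. For an entire curve, (7) and $m_j\ge0$ give
$N(r,S)\le C_0T(r)/k$ outside the exceptional set. Here $C_0$ depends neither
on $\ve$ nor on $k$. Apply Theorems~2 and~3 with $\ve/2$, and then choose $k$
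so that $CC_0/k\le\ve/2$.

The last assertion holds because the smallest admissible sets have $q-\kappa$
elements, and $u^*\omega$ is comparable to $a_u$.
\end{proof}

\chapter{Hyperbolic and nonhyperbolic complements}

For an almost complex manifold $Y$ and $\xi\in TY$, the Kobayashi--Royden
pseudonorm $F_Y(\xi)$ is the infimum of $1/r$ over all curves
$u:\Delta\to Y$ with $du(0)\partial_x=r\xi$, $r>0$. By a theorem of Kruglikov
(\cite{Kr}), the length pseudodistance of $F_Y$ is the Kobayashi
pseudodistance $d_Y$ of \cite{KO}. The manifold $Y$ is \emph{complete
hyperbolic} if $d_Y$ is a complete distance. An open set $Y\subset M$ is
\emph{hyperbolically embedded} if $F_Y(\xi)\ge c|\xi|$ for some $c>0$.

\begin{theorem}
Let $D_1,\dots,D_q$ be ample hypersurfaces such that no set of two points
meets all of them. This holds, for instance, if $q\ge2n+1$ and no $n+1$ of
them have a common point. Put $Y=M\setminus\bigcup D_j$.

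{\rm(i)} There is $k$ with the following property. Suppose that, for each
$j$, an entire curve either lies in $D_j$ or has no intersection with $D_j$
of multiplicity at most $k$. Then the curve is constant.

{\rm(ii)} There is $c>0$ such that
\[
F_Y(\xi)\ge c\,\Bigl(|\xi|+\sum_j\frac{|dv_j(\xi)|}{1+v_j}\Bigr).
\]
Consequently $Y$ is hyperbolically embedded and complete hyperbolic.

{\rm(iii)} Every curve $\Delta\setminus\{0\}\to Y$ extends to a curve
$\Delta\to M$.
\end{theorem}

\begin{proof}
(i) The empty set is not admissible. So $\theta_u\ge2\ve\,a_u$ for some
$\ve>0$ and all curves $u$. Curves of infinite area are then excluded by
Theorem~4(ii).

A curve of finite area extends to the sphere by removal of singularities
(\cite{MS}, Theorem~4.1.2). Let $A$ be its area. Let $S$ consist of $\infty$
and of all its intersections with the $D_j$ that do not contain it. Then
$\#S\le1+C_0A/k$, and Theorem~2 gives $2\ve A\le\ve A+CC_0A/k$. For large $k$
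this forces $A=0$.

(ii) We first show that $|du(0)|$ is bounded over all curves $u:\Delta\to Y$.
Otherwise Brody's reparametrization (\cite{KO}) gives a nonconstant entire
curve in $M$ which is a locally uniform limit of curves in $Y$. An isolated
intersection with $D_j$ has positive index, and so it persists under small
perturbations. Hence the limit curve omits each $D_j$ that does not contain
it. This contradicts (i).

By elliptic regularity the curves $u:\Delta\to Y$ are therefore uniformly
bounded in $C^2$ on $\Delta_{1/2}$. Fix $j$, write $v_j=-d_j^{-1}\log|s|$, and
put $w=v_j\circ u$. By (1) we have $w=H+p$ on $\Delta_{1/2}$. Here $H$ is
harmonic, and $p$ is the potential of $u^*\omega_j+d(u^*\beta_j)$, formed as
in Proposition~2. Both $u^*\omega_j$ and $u^*\beta_j$ are uniformly bounded,
so $|p|\le C$ and $|p(z)-p(0)|\le C|z|\log(1/|z|)$. Since $H\ge-C$,
Harnack's inequality gives
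\[
|w(z)-w(0)|\le C|z|\bigl(1+w(0)+\log(1/|z|)\bigr),\qquad|z|\le1/4 .
\]
Put $\sigma=|s(u(0))|\le1$. For a small constant $c'$ we have
$|s\circ u|\ge\sigma/2$ on $|z|\le c'\sigma$, and so the second derivatives
of $w$ are $O(\sigma^{-2})$ there. Take $|z|=c'\sigma^2$ in Taylor's formula.
Since $\log(1/\sigma)=d_jw(0)$, we get $|dw(0)|\le C(1+w(0))$. This proves
the estimate for $F_Y$.

It follows that $d_Y$ dominates a multiple of the Riemannian distance, and
that the functions $\log(1+v_j)$ are Lipschitz for $d_Y$. So $d_Y$-bounded
sets are relatively compact in $Y$, and $d_Y$ is complete.

(iii) Apply (ii) on the universal cover of the punctured disc. We get
$|du(z)|\le C/(|z|\log(1/|z|))$. The area near $0$ is therefore finite, and
the singularity is removable.
\end{proof}

For hyperplanes the two-point condition cannot be weakened.

\begin{prop}
Let $J$ be tamed by the Fubini--Study form on $\C P^n$, and let
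$D_1,\dots,D_q$ be hypersurfaces in the class of a hyperplane. A nonconstant
entire curve which, for each $j$, lies in $D_j$ or omits it exists if and
only if some set of two points meets all the $D_j$. Moreover, the coefficient
$q-\kappa$ in Theorem~4 cannot be increased.
\end{prop}

\begin{proof}
Choose $x\ne y$ such that $\kappa$ of the hypersurfaces meet $\{x,y\}$. By
Gromov's theorem (\cite{Gro}) there is a pseudoholomorphic sphere $f$ of
degree one with $f(0)=x$ and $f(\infty)=y$. Each $D_j$ either contains it or
meets it exactly once, with multiplicity one.

So the curve $f(e^z)$ lies in or omits each of the $\kappa$ chosen
hypersurfaces. Together with Theorem~5(i) this proves the first assertion.
Normalize $\omega$ so that all $d_j=1$. For the closed curves $f(z^m)$ with
$m>k$ we have $\sum_jn_k(D_j)=(q-\kappa)m$. For $f(e^z)$ we have
$\sum_jN_k(r,D_j)\le(q-\kappa+o(1))T_\omega(r)$ by (7).
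\end{proof}

In real dimension four every tame structure on $\C P^2$ has lines, and
Theorem~5 for five of them gives Duval's theorem. In higher dimensions the
existence of hypersurfaces is a condition on $J$. The following standard
consequence of Donaldson's theory shows that it can always be met.

\begin{prop}
Let $(M^{2n},\omega)$ be a closed symplectic manifold with $[\omega]$
integral. For every $q$ and all large $d$ there are submanifolds
$D_1,\dots,D_q$ dual to $d[\omega]$, no $n+1$ of which have a common point,
and an $\omega$-tame structure for which all of them are hypersurfaces.
\end{prop}

\begin{proof}
Fix a compatible structure $J_0$ and a Hermitian line bundle $L$ with Chern
form $\omega$. Use the metrics defined by $d\cdot\omega$ and $J_0$. Call a
sequence of sections of $\C^r\otimes L^d$ asymptotically holomorphic if it is
bounded in $C^2$ and its $\bar\partial$ is $O(d^{-1/2})$ in $C^1$. By the
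theorem of Donaldson and Auroux (\cite{Do,Au}), for large $d$ such a sequence
has arbitrarily $C^1$-small asymptotically holomorphic perturbations which
are $\eta$-transverse to zero, with $\eta>0$ independent of $d$. This means
that wherever $|s|<\eta$, the derivative $\nabla s$ has a right inverse of
norm at most $1/\eta$.

Start with $s_1=\dots=s_q=0$ and apply this in turn to each subfamily of at
most $n$ sections. Take each perturbation small enough to preserve the
transversality already obtained. A further arbitrarily small generic
perturbation removes the common zeros of any $n+1$ sections. Put
$D_j=s_j^{-1}(0)$.

We look for $J$ whose $(0,1)$-space is the graph of a bundle map
$\mu:T^{0,1}_{J_0}\to T^{1,0}_{J_0}$. The submanifold $D_j$ is $J$-invariant
if $\partial s_j\circ\mu=-\bar\partial s_j$ along $D_j$. Near any point,
uniform transversality gives a solution $\mu=O(d^{-1/2})$ of these equations
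for all the $D_j$ through that point. The equations are affine in $\mu$, so a
partition of unity gives a global solution of the same size. For large $d$
the resulting structure is tamed by $\omega$.
\end{proof}

Thus every closed integral symplectic manifold contains $2n+1$ Donaldson
hypersurfaces whose complement is complete hyperbolic for \emph{every} tame
structure that makes them complex, and such structures exist. The truncation
level $k$ obtained here depends on the structure through a compactness
argument. Can it be estimated explicitly in terms of $\ve$, the derivatives
of $J$ and the geometry of the hypersurfaces?

\begin{thebibliography}{MMM}

\bibitem[AP]{AP} T.~T.~H.~An, H.~T.~Phuong, \emph{An explicit estimate on
multiplicity truncation in the second main theorem for holomorphic curves
encountering hypersurfaces in general position in projective space},
Houston J. Math. 35 (2009).

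\bibitem[Au]{Au} D.~Auroux, \emph{Asymptotically holomorphic families of
symplectic submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.

\bibitem[Bu]{Bu} P.~Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.

\bibitem[Do]{Do} S.~K.~Donaldson, \emph{Symplectic submanifolds and
almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem[D1]{D1} J.~Duval, \emph{Un th\'eor\`eme de Green presque complexe},
Ann. Inst. Fourier 54 (2004), 2357--2367.

\bibitem[D2]{D2} J.~Duval, \emph{An elliptic second main theorem},
arXiv:1810.03830.

\bibitem[Er]{Er} A.~Eremenko, \emph{A Picard type theorem for holomorphic
curves}, Period. Math. Hungar. 38 (1999), 39--42.

\bibitem[ES]{ES} A.~Eremenko, M.~Sodin, \emph{The value distribution of
meromorphic functions and meromorphic curves from the point of view of
potential theory}, Algebra i Analiz 3 (1991); St. Petersburg Math. J. 3
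(1992), 109--136.

\bibitem[Gre]{Gre} M.~Green, \emph{The hyperbolicity of the complement of
$2n+1$ hyperplanes in general position in $P_n$, and related results},
Proc. Amer. Math. Soc. 66 (1977), 109--113.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic
manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[Ho]{Ho} L.~H\"ormander, \emph{The analysis of linear partial
differential operators I}, Springer, 1983.

\bibitem[HC]{HC} D.~T.~Huynh, Y.~Chen, \emph{On the value distribution theory
of $J$-holomorphic Brody curves}, arXiv:2611.37427.

\bibitem[IR]{IR} S.~Ivashkovich, J.-P.~Rosay, \emph{Schwarz-type lemmas for
solutions of $\bar\partial$-inequalities and complete hyperbolicity of almost
complex manifolds}, Ann. Inst. Fourier 54 (2004), 2387--2435.

\bibitem[Kr]{Kr} B.~Kruglikov, \emph{On the Kobayashi--Royden pseudonorm for
almost complex manifolds}, arXiv preprint, August 1997.

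\bibitem[KO]{KO} B.~Kruglikov, M.~Overholt, \emph{Pseudoholomorphic mappings
and Kobayashi hyperbolicity}, Differential Geom. Appl. 11 (1999), 265--277.

\bibitem[MS]{MS} D.~McDuff, D.~Salamon, \emph{$J$-holomorphic curves and
symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Sa]{Sa} B.~Saleur, \emph{Un th\'eor\`eme de Bloch presque complexe},
Ann. Inst. Fourier 64 (2014), 401--428.

\bibitem[Za]{Za} M.~Zaidenberg, \emph{Hyperbolicity in projective spaces},
RIMS K\^oky\^uroku 819 (1993), 136--156.

\end{thebibliography}

\end{document}
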